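\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cond}{\operatorname{cond}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Positive operators and bilinear forms with Kloosterman sums}
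\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound bilinear (Type II) sums of Kloosterman sums to an arbitrary modulus $c$ by averaging positive operators over short unipotent segments in $\SL_2(\Z/c\Z)$. For sums of length $\sqrt c$ we save $c^{-3/40}$, improving the savings $c^{-1/700}$ of Pascadi and $c^{-1/32}$ of Blomer--Pascadi. Under the Lindel\"of hypothesis for Dirichlet $L$-functions, the saving on initial intervals becomes $c^{-1/12}$ for every modulus. We give an application to the large sieve for exceptional cusp forms.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Brief background}
Let $S(m,n;c):=\sum_{x\in(\Z/c\Z)^\times}e((mx+n\bar x)/c)$, where $e(t):=\exp(2\pi it)$. Given intervals $\mI,\mJ\subset\Z$ with at most $N\le c$ elements, complex sequences $(\alpha_m)_{m\in\mI}$, $(\beta_n)_{n\in\mJ}$, and $a\in(\Z/c\Z)^\times$, we study
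\begin{equation}\label{eq:form}
 \mathcal B(\alpha,\beta):=\mathop{\sum\sum}_{\substack{m\in\mI,\ n\in\mJ\\(m,n,c)=1}}\alpha_m\beta_nS(am,n;c).
\end{equation}
Orthogonality and Weil's bound give
\begin{equation}\label{eq:trivial}
 \mathcal B(\alpha,\beta)\ll\|\alpha\|\|\beta\|c^{o(1)}\min(c,N\sqrt c),
\end{equation}
with $\ell^2$ norms on the right. The two estimates meet at $N=\sqrt c$, which is the decisive length in applications such as moments of twisted $L$-functions. At this length one hopes to gain a further factor $c^{-1/4}$.

Power savings at $N=\sqrt c$ were obtained by Blomer--Mili\'cevi\'c \cite{BM} for suitably factorable moduli, and by Kowalski--Michel--Sawin \cite{KMS1} for primes, where they saved $c^{-1/64}$. Shkredov \cite{Sh} treated prime moduli through $\SL_2(\mathbb F_p)$. The first bounds for all moduli are due to Pascadi \cite[Theorem 1.1]{Pa}, who saved $c^{-1/700}$ (and $c^{-1/276}$ for bounded $\alpha$), and independently to Mili\'cevi\'c--Qin--Wu \cite{MQW}, who saved $c^{-1/100}$. For special moduli, such as $p^2$ or $pq$ with primes $p\asymp q$, the method of \cite{Pa} saves $c^{-1/12}$. To our knowledge the best saving in the literature, both for general and for prime moduli, is $c^{-1/32}$, due to Blomer--Pascadi \cite[Theorem 1.1]{BP}.

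\subsection{Main results}
We use the same representation of $\SL_2(\Z/c\Z)$ as \cite{Pa,BP}. Those papers estimate a moment of the singular values of the Kloosterman matrix. Here we follow a single vector, through the rank-one operator that it defines.

\begin{theorem}\label{thm:main}
Let $c\in\Z_+$, and let $\mI,\mJ\subset\Z$ be intervals with $|\mI|,|\mJ|\ll c^{1/2+o(1)}$. For all complex sequences $(\alpha_m)_{m\in\mI}$, $(\beta_n)_{n\in\mJ}$ and all $a\in(\Z/c\Z)^\times$,
\[
 \mathop{\sum\sum}_{\substack{m\in\mI,\ n\in\mJ\\(m,n,c)=1}}\alpha_m\beta_nS(am,n;c)\ll\|\alpha\|\|\beta\|c^{1-\frac3{40}+o(1)}.
\]
\end{theorem}

This is a case of Theorem \ref{thm:general}, which improves on \eqref{eq:trivial} for every modulus when
\[
 c^{5/12+\eps}\le N\le c^{5/7-\eps}.
\]
The corresponding range in \cite[Theorem 1.1]{BP} is $c^{13/28+\eps}\le N\le c^{7/12-\eps}$, and our bound is smaller throughout it. For prime moduli, \cite{KMS2} reaches the shorter length $c^{3/8+\eps}$, and \cite{Sh} gives small savings up to $c^{1-\eps}$.

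The exponent $3/40$ reflects the possibility that some Dirichlet character sums are abnormally large. Consider the statement
\begin{equation}\tag{LH}\label{eq:LH}
 \sum_{m\le M}\psi(m)\ll_\eps M^{1/2}q^\eps\qquad\text{for all $M,q\ge1$ and all non-principal $\psi$ modulo $q$.}
\end{equation}
It is a standard consequence of the Lindel\"of hypothesis for Dirichlet $L$-functions, and so of the generalized Riemann hypothesis (GRH). It extends to all moduli the saving that \cite{Pa} obtains for $p^2$ and $pq$.

\begin{theorem}\label{thm:LH}
Assume \eqref{eq:LH}. If $\mI=\{1,\dots,M\}$ in Theorem \ref{thm:main}, then $\frac3{40}$ may be replaced by $\frac1{12}$.
\end{theorem}

\begin{remark}
Hughes \cite{Hu} cites an announcement by Alp\"oge, dated 20 November 2026, of GRH for Dirichlet $L$-functions, with a Lean formalization. That result would make Theorem \ref{thm:LH} unconditional. We have not examined it, so we keep \eqref{eq:LH} as a hypothesis. Theorem \ref{thm:main} does not depend on it. Neither theorem reaches the hoped-for saving $c^{-1/4}$; see \S\ref{ss:limits}.
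\end{remark}

\subsection{An application}
Take an orthonormal basis of Maass cusp forms for $\Gamma_0(q)$, with eigenvalues $\lambda_j$ and Fourier coefficients $\rho_j(n)$ at $\infty$, normalized as in \cite{DI,Pa}. For $\lambda_j<\frac14$ put $\theta_j:=(\frac14-\lambda_j)^{1/2}$.

\begin{corollary}\label{cor:sieve}
Let $q\in\Z_+$, $1\le N\le\sqrt q$ and $X:=q^{12/11}/N$. For any complex sequence $(\alpha_n)_{N<n\le2N}$ supported on $(n,q)=1$,
\[
 \sum_{\lambda_j<1/4}X^{2\theta_j}\Big|\sum_{N<n\le2N}\alpha_n\rho_j(n)\Big|^2\ll q^{o(1)}\|\alpha\|^2.
\]
\end{corollary}

At $N=\sqrt q$ this gives $X=q^{1/2+1/11}$ for every level. Without the coprimality condition, \cite{DI} gives $q^{1/2}$ and \cite{BP} gives $q^{1/2+1/29}$. For specially factorable levels, \cite{Pa} gives $q^{1/2+1/10}$.

\section{Outline}

\subsection{Structure of the paper}
The proof has three steps.
\begin{itemize}
\item[I] (\emph{Orthogonality}, \S\ref{sec:rep}). We attach an operator $E_\psi$ to each Dirichlet character $\psi$, and prove a Bessel inequality for the conjugates of these operators.
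\item[II] (\emph{Positivity}, \S\ref{sec:pos}). We show that a large bilinear form produces a positive operator that correlates with these conjugates along a short random walk.
\item[III] (\emph{Counting}, \S\ref{sec:count}). We bound the collision probabilities of the walk after two and after three steps.
\end{itemize}
They are combined in \S\ref{sec:bil}, and Corollary \ref{cor:sieve} is deduced in \S\ref{sec:sieve}. Apart from textbook facts, the only result quoted in the proof of Theorem \ref{thm:main} is a fourth moment bound for character sums \cite{CS}. The rest of this section is an informal sketch for prime $c$ and $N=\sqrt c$.

\subsection{First steps: positivity}
Up to a factor $c$, the form \eqref{eq:form} is an inner product of two vectors. One is almost an eigenvector for about $\sqrt c$ upper unipotent matrices, and the other for as many lower unipotent matrices. Suppose that they have correlation $\eta$, and let $D$ be the projection onto the frequencies in $a\mI$.

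Averaging $D$ by conjugation over the two unipotent segments gives an operator that dominates an explicit positive operator, of Hilbert--Schmidt norm $K\gg\eta^4$. We pair the two operators and expand the indicator of $\mI$ in Dirichlet characters. This gives
\[
 K^2\le\sum_\psi s(\psi)b(\psi),
\]
where $s(\psi)$ is a normalized character sum over $\mI$, typically of size $c^{-3/4}$.

\subsection{The key step: two bounds for the same coefficients}
Each $b(\psi)$ can be written as an average over a three-step walk on $(\Z/c\Z)^2$, and also as an average over a two-step walk. The first description gives $\sum|b(\psi)|\lesssim\eta^2c^{1/4}$. The second gives $\sum|b(\psi)|^2\lesssim K^2$, apart from a sparse set of characters.

We use the first bound when $|s(\psi)|\le Zc^{-3/4}$. For the other characters we use the second bound, together with $\sum|s(\psi)|^4\lesssim c^{-2}$. Hence
\[
 \eta^6\lesssim Zc^{-1/2}\qquad\text{or}\qquad\eta^4\lesssim Z^{-1}c^{-1/4},
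\]
and $Z=c^{1/20}$ gives $\eta\lesssim c^{-3/40}$. Under \eqref{eq:LH}, the first alternative holds with $Z=c^{o(1)}$.

\subsection{Comments on the method}\label{ss:limits}
The principal character alone contributes up to $\eta^2c^{-1/2}$, so $c^{-1/12}$ is the limit of this argument.

The link between Kloosterman matrices and the projective line comes from \cite{Sh,Pa}. Averaging positive Hermitian forms over a group is in the spirit of Bernstein--Reznikov \cite{BR}, and the functions $F_\psi^B$ below are finite analogues of Rankin--Selberg integrals. Proposition \ref{prop:three} is close to the counts of words of length six in \cite[\S6]{Pa} and \cite{Sh}. Proposition \ref{prop:two} combines rational approximation with the divisor bound, as in Heath-Brown \cite{HB} and Cilleruelo--Garaev \cite{CG}; see \cite{KSWX} for this device in Type I sums.

\section{Preliminaries}

\subsection{Notation}
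From now on, $A\lesssim B$ means $A\ll_\eps c^\eps B$ for every $\eps>0$. Dirichlet characters vanish on non-units, and $\psi_0$ is the principal character modulo $c$. For $d\mid c$, a character modulo $c$ \emph{factors through $d$} if its conductor divides $d$, and we then also regard it as a character of $(\Z/d\Z)^\times$. There are $\lesssim1$ real characters modulo $c$, so the fibres of $\psi\mapsto\psi^2$ have size $\lesssim1$. We write $\omega(c)$ for the number of primes dividing $c$.

\subsection{Positive operators}
Inner products are linear in the first variable. Operators carry the inner product $\langle A,B\rangle:=\Tr(AB^*)$, with norm $\|\cdot\|_{S^2}$. We write $vv^*$ for the operator $f\mapsto\langle f,v\rangle v$, and $A\preceq B$ if $B-A$ is positive semidefinite. If $0\preceq A\preceq B$, then $\|A\|_{S^2}^2\le\Tr(AB)$.

\begin{lemma}\label{lem:pos}
Let $R$ be a random unitary operator and $\theta$ a random complex number of modulus one, on the same finite probability space. Put $Q:=\E\,\theta R$. If $B\succeq vv^*$, then $\E\,RBR^{-1}\succeq(Qv)(Qv)^*$.
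\end{lemma}

\begin{proof}
For any $f$, Cauchy--Schwarz gives $|\langle f,Qv\rangle|^2\le\E|\langle f,Rv\rangle|^2\le\E\langle RBR^{-1}f,f\rangle$.
\end{proof}

\subsection{Moments of character sums}
Cochrane and Shi \cite{CS} proved that, for every modulus $f$ and every interval $\mI$ of integers,
\begin{equation}\label{eq:CS}
 \sum_{\substack{\chi\bmod f\\\chi\text{ non-principal}}}\Big|\sum_{m\in\mI}\chi(m)\Big|^4\ll_\eps f^{1+\eps}|\mI|^2.
\end{equation}

\begin{lemma}\label{lem:moments}
Let $|\mI|\le N$, and let $d,f$ divide $c$. With $\psi$ running over characters modulo $c$,
\[
 \sum_{\substack{\psi\ne\psi_0\\\cond(\psi)\mid f}}\Big|\sum_{m\in\mI}\psi(m)\Big|^4\lesssim fN^2,
 \qquad
 \sum_{\cond(\psi^2)\mid d}\Big|\sum_{m\in\mI}\psi(m)\Big|^2\lesssim dN+N^2.
\]
\end{lemma}

\begin{proof}
If $\psi$ is induced by $\chi$ modulo $f$, then $\sum_{m\in\mI}\psi(m)=\sum_{g\mid c}\mu(g)\chi(g)\sum_{gm\in\mI}\chi(m)$. The first bound now follows from \eqref{eq:CS} and the divisor bound. In the second sum, $\psi$ runs over $\lesssim1$ cosets of the group of characters factoring through $d$. By orthogonality, each coset contributes at most $d\,\#\{m,m'\in\mI:m\equiv m'\bmod d\}$.
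\end{proof}

\section{Representations and Kloosterman matrices}\label{sec:rep}

\subsection{The Kloosterman matrix}
Let $c\ge2$. Let $\rho$ be the permutation representation of $\GL_2(\Z/c\Z)$ on $V:=L^2(\PP^1(\Z/c\Z))$, with counting measure, so that $(\rho(g)f)(x)=f(g^{-1}x)$. Put $T:=\mat1101$ and $S:=\mat0{-1}10$.

For $m\in\Z/c\Z$, let $v_m\in V$ equal $c^{-1/2}e(mx/c)$ at each affine point $[x:1]$, and $0$ elsewhere. Let $v_n':=\rho(S)v_n$. Each of the systems $(v_m)$ and $(v_n')$ is orthonormal, and
\begin{equation}\label{eq:kl}
 \rho(T)v_m=e(-m/c)v_m,\qquad\langle v_n',v_m\rangle=\frac{S(m,n;c)}c.
\end{equation}
A point $[x:y]$ that is not affine has $p\mid y$ for some prime $p\mid c$, so it is fixed by $T^{c/p}$. If $(m,c)=1$, an eigenfunction of $\rho(T)$ with eigenvalue $e(-m/c)$ therefore vanishes at all such points, and is a multiple of $v_m$. Hence
\begin{equation}\label{eq:proj}
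 v_mv_m^*=\frac1c\sum_{h\bmod c}e(mh/c)\rho(T^h)\qquad\text{if }(m,c)=1.
\end{equation}

\subsection{Operators attached to characters}
For a character $\psi$ modulo $c$, set
\[
 E_\psi:=\sum_{m\bmod c}\psi(m)v_mv_m^*.
\]
Its operator norm is $1$, and $\|E_\psi\|_{S^2}^2=\phi(c)$. The matrix $b=\mat{t_1}*0{t_2}$ sends $v_m$ to a unimodular multiple of $v_{mt_2/t_1}$, so
\begin{equation}\label{eq:borel}
 \rho(b)E_\psi\rho(b)^{-1}=\psi(t_1/t_2)E_\psi.
\end{equation}
Let $X_c$ be the set of primitive column vectors in $(\Z/c\Z)^2$; thus $|X_c|\asymp c^2$. For $z\in X_c$, choose $g_z\in\SL_2(\Z/c\Z)$ with first column $z$. For Hermitian $B$, define
\[
 E_\psi(z):=\rho(g_z)E_\psi\rho(g_z)^{-1},\qquad F_\psi^B(z):=\Tr(BE_\psi(z)).
\]
By \eqref{eq:borel}, these do not depend on the choice of $g_z$, and
\begin{equation}\label{eq:homog}
 F_\psi^B(tz)=\psi^2(t)F_\psi^B(z)\qquad\text{for }t\in(\Z/c\Z)^\times.
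\end{equation}
Write $\psi=\prod\psi_p$ according to the prime powers $q=p^k\,\|\,c$. Under the Chinese remainder theorem, $v_m$ is the tensor product of the local vectors with indices $m\overline{(c/q)}$. So $E_\psi(z)$ is a unimodular constant times $\bigotimes_pE_{\psi_p}(z\bmod q)$.

\begin{lemma}\label{lem:local}
Let $c=q=p^k$ and $z,z'\in X_q$. Put $\gamma:=\det(z',z)$ and $\Gamma:=\langle E_\psi(z),E_{\psi'}(z')\rangle$.
\begin{itemize}
\item[(i)] If $\gamma\notin2p(\Z/q\Z)$, then $\Gamma=0$ unless $\psi'=\bar\psi$. If $\psi'=\psi$ is real, then $\Gamma$ has the same value for all pairs $z,z'$ for which $\gamma$ is a unit.
\item[(ii)] If $\gamma\in2p(\Z/q\Z)$, then $\Gamma=0$ unless $\psi'=\psi$ and $\cond(\psi)\mid2\gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
The matrix $g_{z'}^{-1}g_z$ has lower left entry $\gamma$. After multiplication on the left by a power of $T$, its upper left entry is a unit $t$, and it then equals $\mat10{\gamma/t}1\mat t*0{1/t}$. By \eqref{eq:borel}, we have $\Gamma=\psi^2(t)\Gamma_{\gamma/t}$, where
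\[
 \Gamma_\gamma:=\langle\rho(n_\gamma)E_\psi\rho(n_\gamma)^{-1},E_{\psi'}\rangle,\qquad n_\gamma:=\mat10\gamma1.
\]
So it suffices to study $\Gamma_\gamma$.

(i) Here either $\gamma$ is a unit, or $p=2$ and $\gamma$ is twice a unit. For every unit $t$ we can therefore solve $y\gamma=t-1$, and then
\[
 n_\gamma\mat ty01=\mat1y0t n_\gamma.
\]
Conjugating both operators in $\Gamma_\gamma$ by $\mat1y0t$ gives $\Gamma_\gamma=\psi(t)\psi'(t)\Gamma_\gamma$, which proves the first claim. If $\psi'=\psi$ and $\gamma$ is a unit, conjugation by $\mat\gamma001$ gives $\Gamma_\gamma=\Gamma_1$. This proves the second claim.

(ii) Write $\gamma=2\gamma_0$ with $p\mid\gamma_0$. The matrix $n_\gamma$ permutes the affine points by $x\mapsto x/(1+\gamma x)$. Expanding the square with $x=y+h$, we find
\[
 |\langle\rho(n_\gamma)v_m,v_{m'}\rangle|^2=\frac1{q^2}\sum_{h,y\bmod q}e\Big(\frac{h(m-m'\bar u)}q\Big),
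\]
where
\[
 u:=(1+\gamma y)(1+\gamma y+\gamma h)=1+\gamma h+2\gamma\big(y+\gamma_0y(y+h)\big).
\]
For fixed $h$, the map $y\mapsto y+\gamma_0y(y+h)$ permutes $\Z/q\Z$, because $p\mid\gamma_0$. So $u$ is uniformly distributed on the coset $(1+\gamma h)G$ of the group $G:=1+2\gamma(\Z/q\Z)$. With $\tau_\psi(h):=\sum_m\psi(m)e(mh/q)$, we obtain
\[
 \Gamma_\gamma=\frac1q\sum_{h\bmod q}\tau_\psi(h)\overline{\tau_{\psi'}(h)}\cdot\frac1{|G|}\sum_{u\in(1+\gamma h)G}\overline{\psi'(u)}.
\]
This vanishes unless $\psi'$ is trivial on $G$, that is, unless $\cond(\psi')\mid2\gamma$. If $t$ is a unit, then $t-1\in2(\Z/q\Z)$, so replacing $h$ by $th$ preserves the coset $(1+\gamma h)G$. This substitution multiplies the sum by $\bar\psi(t)\psi'(t)$. Hence $\Gamma_\gamma=0$ unless $\psi'=\psi$.
\end{proof}

\subsection{A Bessel inequality}
Give $X_c$ the uniform probability measure. For $d\mid c$, reduction modulo $d$ embeds $L^2(X_d)$ isometrically in $L^2(X_c)$. Let $\mH_d$ be the subspace of $L^2(X_d)$ orthogonal to $L^2(X_{d'})$ for all proper divisors $d'$ of $d$. Each $\mH_d$ is the tensor product of its local analogues, and $L^2(X_c)=\bigoplus_{d\mid c}\mH_d$. The orthogonal projection $\Pi_d$ onto $\mH_d$ commutes with the actions of $\SL_2(\Z/c\Z)$ and of the scalars.

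\begin{proposition}\label{prop:bessel}
For $d\mid c$ and any Hermitian operator $B$ on $V$,
\[
 \sum_{\psi\bmod c}\|\Pi_dF_\psi^B\|^2\lesssim\frac cd\|B\|_{S^2}^2.
\]
\end{proposition}

\begin{proof}
We first claim that, for each $\psi$ and each $f\in\mH_d$,
\begin{equation}\label{eq:gram}
 \Big\|\sum_{z\in X_c}f(z)E_\psi(z)\Big\|_{S^2}^2\le16^{\omega(c)}\frac{c^3}d\sum_{z\in X_c}|f(z)|^2.
\end{equation}
Operator norms multiply under tensor products, so we may assume that $c=q$ is a power of a prime $p$. The left side is then a Hermitian form in $f$. Its kernel $\Gamma(z,z')$ is that of Lemma \ref{lem:local} with $\psi'=\psi$, and satisfies $|\Gamma|\le q$. This settles the case $d=1$.

Put $q_\psi:=\max(p,\cond(\psi))$, which is a period of $\psi$. By \eqref{eq:proj}, $E_\psi$ is a combination of the $\rho(T^h)$ with $(q/q_\psi)\mid h$. For such $h$ and $z=(x,y)^{\top}$, the matrix $g_zT^hg_z^{-1}=I+h\mat{-xy}{x^2}{-y^2}{xy}$ depends only on $z$ modulo $q_\psi$. So the left side of \eqref{eq:gram} vanishes if $d>q_\psi$.

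Now let $1<d\le q_\psi$. Then $f$ has mean zero, so we may subtract a constant from the kernel. If $p$ is odd and $\psi$ is real, we subtract the common value from Lemma \ref{lem:local}(i); otherwise we subtract nothing. The resulting kernel is bounded by $2q$, and it vanishes unless $q_\psi\mid8\det(z',z)$. Indeed, for non-real $\psi$ this is Lemma \ref{lem:local}, while for real $\psi$ we have $q_\psi=p$ if $p$ is odd and $q_\psi\mid8$ if $p=2$. Each row and column thus has at most $8q^2/q_\psi$ nonzero entries, and Schur's test gives \eqref{eq:gram}.

Let $B_\psi$ be the orthogonal projection of $B$ onto $\mathcal V_\psi:=\operatorname{span}\{E_\psi(z):z\in X_c\}$. For $f:=\overline{\Pi_dF_\psi^B}\in\mH_d$ we have
\[
 \sum_z|f(z)|^2=\sum_zf(z)F_\psi^B(z)=\Big\langle\sum_zf(z)E_\psi(z),B_\psi\Big\rangle.
\]
By \eqref{eq:gram} and $|X_c|\asymp c^2$, it follows that $\|\Pi_dF_\psi^B\|^2\lesssim(c/d)\|B_\psi\|_{S^2}^2$.

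Finally, Lemma \ref{lem:local} shows that $\mathcal V_\psi\perp\mathcal V_{\psi'}$ unless $\psi_p'\in\{\psi_p,\bar\psi_p\}$ for all $p\mid c$. This condition is an equivalence relation with classes of size at most $2^{\omega(c)}$. Therefore $\sum_\psi\|B_\psi\|_{S^2}^2\le2^{\omega(c)}\|B\|_{S^2}^2$.
\end{proof}

Only some characters occur at level $d$. Let $\Psi_d$ be the set of $\psi$ modulo $c$ such that $\psi^2$ factors through $d$, and such that $\psi_p$ is principal whenever $p\,\|\,c$ and $p\nmid d$.

\begin{lemma}\label{lem:support}
If $\psi\notin\Psi_d$, then $\Pi_dF_\psi^B=0$. All characters in $\Psi_d$ factor through one divisor $f$ of $c$ with $f\le8\sqrt{cd}$.
\end{lemma}

\begin{proof}
The function $\Pi_dF_\psi^B$ satisfies \eqref{eq:homog} and depends only on $z$ modulo $d$. So it vanishes unless $\psi^2$ factors through $d$.

Suppose next that $p\,\|\,c$, $p\nmid d$, and $\psi_p$ is non-principal. The local factor of $\Pi_d$ at $p$ is the average over $X_p$. The average of $E_{\psi_p}(z)$ over $X_p$ commutes with $\SL_2(\mathbb F_p)$, which is doubly transitive on $\PP^1(\mathbb F_p)$. It is therefore a combination of the identity and the all-ones matrix. It annihilates constants and has trace $\sum_m\psi_p(m)=0$, so it is zero.

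For the last claim, note that $\psi\in\Psi_d$ is trivial on the squares of the units congruent to $1$ modulo $d$. Let $p^j\,\|\,d$. Locally at $p$, these squares include all residues congruent to $1$ modulo $p^{\max(j,1)}$ if $p$ is odd, and modulo $2^{j+3}$ if $p=2$. So we may take $f=(c,8dd_1)$, where $d_1$ is the product of the primes $p\nmid d$ with $p^2\mid c$. Since $d_1^2\mid c/d$, we have $f\le8\sqrt{cd}$.
\end{proof}

\section{The positivity argument}\label{sec:pos}

In this section $1\le N\le c$, $|\mI|,|\mJ|\le N$, $\|\alpha\|=\|\beta\|=1$, and $\alpha$ is supported on $(m,c)=1$. Put
\[
 H:=\Big\lceil\frac c{10N}\Big\rceil\asymp\frac cN,\qquad U_k:=\begin{pmatrix}1&\bar ak\\0&1\end{pmatrix},\qquad L_x:=ST^xS^{-1}=\begin{pmatrix}1&0\\-x&1\end{pmatrix}.
\]
Let $k_1,k_2,x_1,x_2,x_3$ be independent and uniform in $\{0,\dots,H-1\}$.

\subsection{Averaging a rank-one operator}
Let $D$ be the orthogonal projection onto the span of the $v_{am}$ with $m\in\mI$ and $(m,c)=1$. Let $D'$ be the orthogonal projection onto the span of the $v_n'$ with $n\in\mJ$. Fix $m_0\in\mI$ and $n_0\in\mJ$, and define
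\[
 P:=\E\,e(m_0k_1/c)\rho(U_{k_1}),\qquad Q:=\E\,e(n_0x_1/c)\rho(L_{x_1}).
\]
By \eqref{eq:kl}, $P$ commutes with $D$, and its eigenvalue on $v_{am}$ is $\E\,e((m_0-m)k_1/c)$. For $m\in\mI$ this has real part at least $\frac12$. The same reasoning applies to $Q$ and $D'$. Thus
\begin{equation}\label{eq:PQ}
 \|Pv\|\ge\tfrac12\|Dv\|,\qquad\|Qv\|\ge\tfrac12\|D'v\|\qquad(v\in V).
\end{equation}
Set $\xi:=\sum_m\bar\alpha_mv_{am}$, $w:=Q\xi$ and $\eta:=\|w\|$. By \eqref{eq:kl} and \eqref{eq:PQ},
\begin{equation}\label{eq:eta}
 |\mathcal B(\alpha,\beta)|=c\Big|\Big\langle\sum_n\beta_nv_n',\xi\Big\rangle\Big|\le2c\eta.
\end{equation}

Consider the order-preserving maps
\[
 \mU B:=\E\,\rho(U_{k_1})B\rho(U_{k_1})^{-1},\qquad\mL B:=\E\,\rho(L_{x_1})B\rho(L_{x_1})^{-1},
\]
and let $\mL^*$ be defined like $\mL$, with $-x_1$ in place of $x_1$. Put
\[
 B_0:=ww^*,\qquad B_1:=\mU\mL^*B_0,\qquad K:=\|B_1\|_{S^2}.
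\]

\begin{proposition}\label{prop:chain}
We have $K\ge\eta^4/4$ and $K^2\le\Tr(B_1\cdot\mU\mL^*\mL D)$.
\end{proposition}

\begin{proof}
Two applications of Lemma \ref{lem:pos} give $B_1\succeq(PQ^*w)(PQ^*w)^*$. Since $\xi$ is a unit vector in the range of $D$, \eqref{eq:PQ} gives
\[
 \|PQ^*w\|\ge\tfrac12|\langle Q^*w,\xi\rangle|=\tfrac12\eta^2.
\]
This proves the first bound. Next, $D\succeq\xi\xi^*$, so $\mL D\succeq B_0$ by Lemma \ref{lem:pos}. Hence $0\preceq B_1\preceq\mU\mL^*\mL D$, which gives the second bound.
\end{proof}

\subsection{Passing to a counting problem}
Define random points of $X_c$ by
\begin{equation}\label{eq:walk}
 z_2:=U_{k_1}L_{x_1-x_2}\binom10,\qquad z_3:=L_{x_3}U_{-k_2}z_2,
\end{equation}
and let $\tilde z_j$ be an independent copy of $z_j$. For $d\mid c$ and a character $\chi$ modulo $d$, put
\begin{equation}\label{eq:R}
 R_{j,d}(\chi):=\frac{|X_d|}{\phi(d)}\sum_{t\in(\Z/d\Z)^\times}\chi(t)\Pr(\tilde z_j\equiv tz_j\bmod d).
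\end{equation}
Let $y$ be the density of $z_j\bmod d$ with respect to the uniform measure on $X_d$, and let $y_\chi(z):=\phi(d)^{-1}\sum_t\chi(t)y(tz)$. Expanding the square shows that $R_{j,d}(\chi)=\|y_\chi\|^2\ge0$. If $f\in L^2(X_d)$ satisfies $f(tz)=\chi(t)f(z)$, then $\E f(z_j)$ is the mean of $fy_\chi$, and so
\begin{equation}\label{eq:CSR}
 |\E f(z_j)|\le\|f\|R_{j,d}(\chi)^{1/2}.
\end{equation}
Finally, let
\[
 s(\psi):=\frac1{\phi(c)}\sum_{m\in\mI}\bar\psi(am),\qquad\text{so that}\qquad D=\sum_\psi s(\psi)E_\psi.
\]

\begin{proposition}\label{prop:reduce}
There are complex numbers $b_d(\psi)$ such that
\begin{equation}\label{eq:K}
 K^2\le\frac{N\eta^2}{\phi(c)}+\sum_{d\mid c}\ \sum_{\psi\in\Psi_d\setminus\{\psi_0\}}|s(\psi)b_d(\psi)|,
\end{equation}
and such that, for every $d\mid c$ and every subset $\Psi\subset\Psi_d$,
\begin{align}
 \sum_{\psi\in\Psi}|b_d(\psi)|^2&\lesssim\eta^4\sum_{\chi\bmod d}R_{3,d}(\chi),\label{eq:b1}\\
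 \sum_{\psi\in\Psi}|b_d(\psi)|&\lesssim\eta^2\Big(\frac cd\sum_{\chi\bmod d}R_{3,d}(\chi)\Big)^{1/2},\label{eq:b2}\\
 \sum_{\psi\in\Psi}|s(\psi)b_d(\psi)|&\lesssim K\Big(\frac cd\sum_{\psi\in\Psi}|s(\psi)|^2R_{2,d}(\psi^2)\Big)^{1/2}.\label{eq:b3}
\end{align}
\end{proposition}

\begin{proof}
We have $\mU\mL^*\mL E_\psi=\E\,E_\psi(z_2)$. So Proposition \ref{prop:chain} gives
\[
 K^2\le\sum_\psi s(\psi)\,\E F_\psi^{B_1}(z_2).
\]
By cyclicity of the trace, $F_\psi^{B_1}(z)=\E F_\psi^{B_0}(L_{x_3}U_{-k_2}z)$. Since $\Pi_d$ commutes with the group action, we may define
\begin{equation}\label{eq:bd}
 b_d(\psi):=\E(\Pi_dF_\psi^{B_1})(z_2)=\E(\Pi_dF_\psi^{B_0})(z_3).
\end{equation}
Moreover, $|F_\psi^{B_0}(z)|=|\langle E_\psi(z)w,w\rangle|\le\eta^2$ for all $z$. We use this bound for $\psi_0$, and decompose the other terms by level using Lemma \ref{lem:support}. This gives \eqref{eq:K}.

By \eqref{eq:homog} and \eqref{eq:CSR}, the two expressions in \eqref{eq:bd} give
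\[
 |b_d(\psi)|\le\|\Pi_dF_\psi^{B_0}\|R_{3,d}(\psi^2)^{1/2},\qquad|b_d(\psi)|\le\|\Pi_dF_\psi^{B_1}\|R_{2,d}(\psi^2)^{1/2}.
\]
The first of these implies \eqref{eq:b1}, because $\|\Pi_dF_\psi^{B_0}\|\le\eta^2$. The bounds \eqref{eq:b2} and \eqref{eq:b3} follow from the first and the second respectively, by Cauchy--Schwarz and Proposition \ref{prop:bessel}, since $\|B_0\|_{S^2}=\eta^2$ and $\|B_1\|_{S^2}=K$.
\end{proof}

\section{Counting collisions}\label{sec:count}

Call a random integer \emph{spread} if it lies in $(-H,H)$ and takes each value with probability at most $1/H$. The variables $k_i,x_i$ are spread, and so is the difference of two independent ones. If $k,x$ are independent and spread, the divisor bound gives
\begin{equation}\label{eq:div}
 \Pr(kx\ne0,\ kx\equiv n\bmod g)\lesssim\frac1g+\frac1{H^2}\qquad(n\in\Z,\ g\in\Z_+).
\end{equation}

\begin{proposition}[Three steps]\label{prop:three}
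For $d\mid c$,
\[
 \sum_{\chi\bmod d}R_{3,d}(\chi)\lesssim\Big(1+\frac dH\Big)\Big(1+\frac d{H^2}\Big).
\]
\end{proposition}

\begin{proof}
The sum equals $|X_d|\Pr(\tilde z_3\equiv z_3\bmod d)$. With $k:=k_1-k_2$ and $x:=x_1-x_2$, we have
\[
 z_3=\binom u{-x-x_3u},\qquad u:=1-\bar akx.
\]
A collision requires $kx\equiv\tilde k\tilde x\bmod d$. Once all variables except $x_3$ are fixed, it also determines $x_3$ modulo $d/(u,d)$. This last event has probability $\ll H^{-1}+(u,d)/d$.

If $kx=\tilde k\tilde x=0$, then $u=1$. This case contributes $\ll H^{-2}(H^{-1}+d^{-1})$ to the probability.

Otherwise, by symmetry, we may assume that $\tilde k\tilde x\ne0$. Given $k$ and $x$, the congruence $\tilde k\tilde x\equiv kx$ then has probability $\lesssim d^{-1}+H^{-2}$, by \eqref{eq:div}. Since $a$ is a unit, \eqref{eq:div} also gives
\[
 \E\,(u,d)\le1+\sum_{g\mid d,\ g>1}g\Pr(kx\equiv a\bmod g)\lesssim1+\frac d{H^2}.
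\]
So this case contributes $\lesssim(d^{-1}+H^{-2})(H^{-1}+d^{-1})$. It remains to multiply by $|X_d|\le d^2$.
\end{proof}

\begin{proposition}[Two steps]\label{prop:two}
Let $d\mid c$ and $d\ge H$. There are numbers $R'(\chi)$ such that
\[
 R_{2,d}(\chi)\lesssim\frac d{H^2}+|R'(\chi)|,\qquad
 \sum_{\chi\bmod d}|R'(\chi)|^2\lesssim\frac{d^3}{H^5}\Big(1+\frac{H^2}d\Big)\Big(1+\frac{H^{3/2}}{d^{1/2}}\Big).
\]
\end{proposition}

\begin{proof}
Put $\Delta:=1+H^{3/2}d^{-1/2}$, and $\pi(t):=\Pr(\tilde z_2\equiv tz_2\bmod d)$ for units $t$. Let $R'(\chi)$ be the contribution of $t\ne1$ to \eqref{eq:R}. By Parseval, it suffices to prove that
\begin{equation}\label{eq:pi}
 \pi(1)\lesssim H^{-2},\qquad\max_{t\ne1}\pi(t)\lesssim H^{-3}\Big(1+\frac{H^2}d\Big),\qquad\sum_{t\ne1}\pi(t)\lesssim H^{-2}\Delta.
\end{equation}
The variables $x:=x_1-x_2$, $\tilde x:=\tilde x_1-\tilde x_2$ and $j:=\tilde k_1-k_1$ are independent and spread. The relation $\tilde z_2\equiv tz_2$ is equivalent to
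\begin{equation}\label{eq:system}
 t\equiv1-\bar aj\tilde x,\qquad\tilde x\equiv tx\pmod d.
\end{equation}
As $d\ge H$, each pair $(t,\tilde x)$ leaves $O(1)$ values of $x$. The event $j\tilde x=0$ has probability $O(1/H)$ and forces $t=1$. So the first two bounds in \eqref{eq:pi} follow from \eqref{eq:div}.

For the third bound, we show that $\lesssim H\Delta$ triples $(x,\tilde x,j)$ in $(-H,H)^3$ satisfy \eqref{eq:system} with some unit $t\ne1$. In such a triple $j\tilde x\ne0$, and then $x\ne0$ because $|\tilde x|<d$. Also
\begin{equation}\label{eq:hyp}
 \tilde x(1+\bar ajx)\equiv x,\qquad t(1+\bar ajx)\equiv1\pmod d.
\end{equation}
Fix $x$. By Dirichlet's approximation theorem, there are integers $\ell,b$ with
\[
 1\le\ell\le(Hd)^{1/2},\qquad|b|\le(d/H)^{1/2},\qquad b\equiv\ell\bar ax\pmod d.
\]

\emph{Case 1: $b\ne0$.} The integer $n:=\tilde x(\ell+bj)$ is congruent to $\ell x$ modulo $d$, and $|n|\le2H^{3/2}d^{1/2}$. So it has $O(\Delta)$ possible values. Each nonzero value gives $\lesssim1$ pairs $(\tilde x,j)$, by the divisor bound. If $n=0$, then $j=-\ell/b$, and \eqref{eq:hyp} determines $\tilde x$ modulo $d$, because $1+\bar ajx$ is a unit. So this $x$ contributes $\lesssim\Delta$ triples.

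\emph{Case 2: $b=0$.} Now $d\mid\ell x$, so $g:=(x^2,d)$ satisfies
\[
 (d/H)^{1/2}\le(x,d)\le g\le(x,d)d^{1/2}.
\]
We have $(x\tilde x,d)=g$ by \eqref{eq:system}, and $\bar ajx\tilde x\equiv x-\tilde x\pmod d$ by \eqref{eq:hyp}. Hence $\tilde x\equiv x\pmod g$, and $\tilde x$ determines $j$ modulo $d/g$. So this $x$ contributes
\[
 \ll\Big(1+\frac Hg\Big)\Big(1+\frac{Hg}d\Big)\ll\Delta+\frac{H(x,d)}{d^{1/2}}\ll\Delta\cdot(x,d)
\]
triples, where we used $d\ge H$.

Since $\sum_{0<|x|<H}(x,d)\lesssim H$, the two cases give $\lesssim H\Delta$ triples in all.
\end{proof}

\section{Bilinear forms with Kloosterman sums}\label{sec:bil}

Theorems \ref{thm:main} and \ref{thm:LH} are the case $N=c^{1/2+o(1)}$ of the following result.

\begin{theorem}\label{thm:general}
Let $c\in\Z_+$ and $1\le N\le c$, and let $\mI,\mJ\subset\Z$ be intervals with $|\mI|,|\mJ|\le N$. For all complex sequences $(\alpha_m)_{m\in\mI}$, $(\beta_n)_{n\in\mJ}$ and all $a\in(\Z/c\Z)^\times$,
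\begin{equation}\label{eq:general}
 \mathcal B(\alpha,\beta)\ll\|\alpha\|\|\beta\|c^{1+o(1)}\Big(\frac1{c^{1/12}}+\frac{N^{1/4}}{c^{1/5}}+\frac{N^{7/20}}{c^{1/4}}\Big).
\end{equation}
If \eqref{eq:LH} holds and $\mI=\{1,\dots,M\}$, then
\begin{equation}\label{eq:generalLH}
 \mathcal B(\alpha,\beta)\ll\|\alpha\|\|\beta\|c^{1+o(1)}\Big(\frac1{c^{1/12}}+\frac{N^{1/3}}{c^{1/4}}\Big).
\end{equation}
\end{theorem}

\subsection{Sequences supported on units}
We first prove the theorem when $\alpha$ is supported on $(m,c)=1$. We may take $c\ge2$ and $\|\alpha\|=\|\beta\|=1$. By \eqref{eq:eta}, it suffices to bound $\eta$. Let $\Sigma_d$ be the inner sum in \eqref{eq:K}, and put
\[
 \Theta:=\frac{N^{5/2}}{c^2}\Big(1+\frac{N^2}c\Big)^{1/2},\qquad W:=\Theta^2\Big(1+\frac c{N^{3/2}}\Big).
\]

\emph{Levels $d<H$.} Here $\sum_\chi R_{3,d}(\chi)\lesssim1$ by Proposition \ref{prop:three}, and $dN\ll c$. Cauchy--Schwarz, \eqref{eq:b1} and the second bound of Lemma \ref{lem:moments} give
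\begin{equation}\label{eq:low}
 \Sigma_d\lesssim\eta^2\frac{(dN+N^2)^{1/2}}c\ll\eta^2\Big(\frac1{\sqrt c}+\frac Nc\Big).
\end{equation}

\emph{Levels $d\ge H$.} Let $Y>0$ be a parameter, and set $\sigma:=Y(N/c)^2$. By \eqref{eq:b2} and Proposition \ref{prop:three}, the characters with $|s(\psi)|\le\sigma$ contribute
\begin{equation}\label{eq:small}
 \lesssim\sigma\eta^2\Big(\frac cH\Big(1+\frac c{H^2}\Big)\Big)^{1/2}\asymp\eta^2Y\Theta
\end{equation}
to $\Sigma_d$. Let $\Psi$ be the set of the remaining non-principal characters in $\Psi_d$. Lemmas \ref{lem:moments} and \ref{lem:support} give
\[
 \sum_{\psi\in\Psi}|s(\psi)|^4\lesssim\frac{(cd)^{1/2}N^2}{c^4}\le\frac{N^2}{c^3}.
\]
We now insert Proposition \ref{prop:two} into \eqref{eq:b3}. For the term $d/H^2$, we use $|s(\psi)|^2\le\sigma^{-2}|s(\psi)|^4$ to get
\[
 \frac cd\sum_{\psi\in\Psi}|s(\psi)|^2\frac d{H^2}\lesssim\frac{N^2}{\sigma^2c^2H^2}\asymp\frac1{Y^2}.
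\]
For the term $R'$, Cauchy--Schwarz gives
\[
 \Big(\frac cd\sum_{\psi\in\Psi}|s(\psi)|^2|R'(\psi^2)|\Big)^2\lesssim\frac{N^2}{c^{3/2}H^5}(d+H^2)(d^{1/2}+H^{3/2})\ll W,
\]
where the last step uses $d\le c$ and $H\asymp c/N$. So $\Psi$ contributes
\begin{equation}\label{eq:large}
 \lesssim K\big(Y^{-1}+W^{1/4}\big).
\end{equation}

\emph{Optimization.} Inserting \eqref{eq:low}, \eqref{eq:small} and \eqref{eq:large} into \eqref{eq:K} gives
\[
 K^2\lesssim\eta^2\Big(\frac1{\sqrt c}+\frac Nc+Y\Theta\Big)+K\big(Y^{-1}+W^{1/4}\big).
\]
We solve this quadratic inequality, recall that $K\ge\eta^4/4$, and take $Y:=\Theta^{-2/5}$. The result is
\[
 \eta^8\lesssim\eta^2\Big(\frac1{\sqrt c}+\frac Nc+\Theta^{3/5}\Big)+\Theta^{4/5}+W^{1/2},
\]
and therefore
\begin{equation}\label{eq:final}
 \eta\lesssim c^{-1/12}+(N/c)^{1/6}+\Theta^{1/10}+W^{1/16}.
\end{equation}
Note that $\Theta^{1/10}\asymp N^{1/4}c^{-1/5}+N^{7/20}c^{-1/4}$.

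To prove \eqref{eq:general}, we may assume that $c^{2/5}\le N\le c^{5/7}$. Indeed, a smaller $N$ may be increased to $c^{2/5}$ without changing the order of the bound, and for a larger $N$ the bound follows from $\eta\le1$. In this range we have $(N/c)^{1/6}\le N^{1/4}c^{-1/5}$, and
\[
 \frac W{\Theta^{8/5}}\asymp\Big(\frac N{c^{4/5}}+\frac{N^{7/5}}c\Big)\Big(1+\frac c{N^{3/2}}\Big)\ll1.
\]
So the second and fourth terms of \eqref{eq:final} are $O(\Theta^{1/10})$, and \eqref{eq:general} follows.

\emph{The conditional bound.} Suppose that \eqref{eq:LH} holds and $\mI=\{1,\dots,M\}$. Then $|s(\psi)|\lesssim N^{1/2}/c$ for all $\psi\ne\psi_0$. So we may choose $Y\lesssim cN^{-3/2}$ such that $\Psi$ is always empty. Only \eqref{eq:low} and \eqref{eq:small} remain, and they give
\[
 \eta^6\lesssim\frac1{\sqrt c}+\frac Nc+\frac{N^2}{c^{3/2}}.
\]
The middle term is the geometric mean of the other two, so \eqref{eq:generalLH} follows.

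\subsection{General sequences}
Split \eqref{eq:form} according to $g:=(m,c)$, and put $c':=c/g$. If $p\mid g$, then $p\mid m$ and $p\nmid n$. The local Kloosterman sum at $p$ is then $-1$ if $p\,\|\,c$, and $0$ if $p^2\mid c$. So only square-free $g$ with $(g,c')=1$ contribute. For these, twisted multiplicativity gives the contribution
\[
 \mu(g)\sum_{\substack{m\in\mI\\(m,c)=g}}\ \sum_{\substack{n\in\mJ\\(n,g)=1}}\alpha_m\beta_nS(a\bar g^2m,n;c').
\]
This is a bilinear form on the same intervals, whose first sequence is supported on $(m,c')=1$.

If $N\le c'$, we apply the case already proved. This suffices, because all powers of $c$ in \eqref{eq:general} and \eqref{eq:generalLH} are positive after multiplying out.

If $N>c'$, we cut each interval into $O(N/c')$ pieces of length at most $c'$. By \eqref{eq:kl}, each pair of pieces gives a matrix of norm at most $c'$. The total is $O(N\|\alpha\|\|\beta\|)$, which is admissible in both bounds because $N\le c^{3/4}N^{1/3}$.

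Summing over $g\mid c$ completes the proof of Theorem \ref{thm:general}.\qed

\section{Large sieve for exceptional cusp forms}\label{sec:sieve}

\begin{proof}[Proof of Corollary \ref{cor:sieve}]
We may assume that $q$ is large. Put $C:=NX=q^{12/11}$. It is shown in \cite[\S9, proof of the large sieve for composite levels]{Pa}, by the Kuznetsov formula and before any factorization of $q$ is used, that the sum to be estimated is
\[
 \ll q^{o(1)}\|\alpha\|^2+\sum_{\substack{C/4<c\le C\\q\mid c}}\frac1c\ \sup_{|\beta_n|=|\gamma_n|=|\alpha_n|}\Big|\sum_{N<m,n\le2N}\beta_m\gamma_nS(m,n;c)\Big|.
\]
Split the inner sum according to $g:=(m,n,c)$, which is coprime to $q$, and use
\[
 S(m,n;c)=\frac{\phi(c)}{\phi(c/g)}S(m/g,n/g;c/g).
\]
We apply \eqref{eq:general} with modulus $c/g$ and length $O(N/g)$. Since $N\le C^{11/24}\le C^{7/15}$, the first term of \eqref{eq:general} dominates. So the part of the inner sum with a given $g$ is
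\[
 \ll C^{11/12+o(1)}g^{1/12}\sum_{g\mid n}|\alpha_n|^2.
\]
At most $C/(gq)$ of the moduli $c$ are divisible by $gq$. By the divisor bound, the sum over $c$ is therefore $\ll C^{11/12+o(1)}q^{-1}\|\alpha\|^2=q^{o(1)}\|\alpha\|^2$.
\end{proof}

\end{document}
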